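\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cl{\textnormal{cl}}
\def\Sh{\textnormal{Sh}}
\def\sign{\textnormal{sign}}
\def\W{\mathcal W}
\def\M{\mathcal M}
\def\til{\widetilde}

\title{Higher connectivity of commutator subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give the commutator subgroup $G'$ of a group $G$ the word metric defined by all commutators of $G$. Calegari and Zhuang proved that $G'$ is large scale simply connected if $G$ is finitely presented, and asked whether it is large scale $k$-connected for all $k$. We prove this for torsion-free word-hyperbolic groups; in the nonelementary case $G'$ is also $k$-connected at infinity. In general the answer is no, even for $k=2$ and a group with a finite aspherical presentation. Along the way we show that every word-hyperbolic group has globally stable cylinders.
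\end{abstract}

\maketitle

\section{Introduction}

For a group $G$, write $S$ for the set of its commutators and $G'$ for the subgroup they generate. Distance in the Cayley graph $C_S(G')$ is commutator length, $d(g,h)=\cl(g^{-1}h)$. This metric is bi-invariant, and the graph is usually not locally finite.

A {\em thickening} of a metric space $X$ is a metric space which contains $X$ isometrically and lies within bounded distance of it. Following Gromov \cite{Gromov}, $X$ is {\em large scale $k$-connected} if each thickening of $X$ has a $k$-connected thickening. Calegari--Zhuang \cite{CZ} proved that $C_S(G')$ is large scale $1$-connected when $G$ is finitely presented, and one-ended when $G$ is torsion-free, nonelementary and word-hyperbolic. They asked (\cite{CZ}, Question~3.8) whether $C_S(G')$ is large scale $k$-connected for all $k$ whenever $G$ is finitely presented. For free groups they record an approach through rewriting systems, due to Bartholdi, which they leave unverified. The coarse geometry of bi-invariant metrics has since been much studied (see e.g.\ \cite{BGKM,KKMMM,LV,MSV}), but we know of no answer to this question, even for nonabelian free groups.

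Our first two theorems, proved in \S~\ref{free_section} and \S~\ref{hyperbolic_section}, extend both results of \cite{CZ} to all dimensions for hyperbolic groups.

\begin{thmA}
If $G$ is a torsion-free word-hyperbolic group, then $C_S(G')$ is large scale $k$-connected for every $k$.
\end{thmA}

\begin{thmB}
If in addition $G$ is nonelementary, then $C_S(G')$ is $k$-connected at infinity for every $k$.
\end{thmB}

Our third theorem, proved in \S~\ref{example_section}, answers the question in the negative. Thus $k=1$ is the best possible conclusion for finitely presented groups, even if one assumes a finite $K(G,1)$.

\begin{thmC}
There is a group $G$ with a finite aspherical presentation for which $C_S(G')$ is not large scale $2$-connected.
\end{thmC}

We reduce Theorem~A to the case of free groups by means of {\em globally stable cylinders}. Rips--Sela \cite{RS} introduced these, and asked whether every torsion-free hyperbolic group has them. They were constructed for cubulated hyperbolic groups by Lazarovich--Sageev \cite{LaS}, and for residually finite hyperbolic groups by Petyt--Spriano--Zalloum \cite{PSZ}. A hyperbolic group which is not residually finite has been announced in \cite{OAI}. We give a direct construction for all hyperbolic groups, which answers the question of Rips--Sela (Corollary~\ref{cylinders}). This construction allows torsion, but our proof of Theorem~A does not.

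\section{Definitions and basic properties}\label{definition_section}

The {\em Rips complex} $P_r(X)$ of a metric space $X$ has a simplex for each finite subset of diameter at most $r$. An {\em $r$-map} from a finite simplicial complex $K$ to $X$ is a simplicial map $K\to P_r(X)$; that is, a map on vertices taking adjacent vertices to points at distance at most $r$.

Two $r$-maps which differ by at most $b$ at each vertex are contiguous, hence homotopic, in $P_{r+b}(X)$. Most of our homotopies are finite sequences of such steps.

\begin{lemma}\label{rips}
A metric space $X$ is large scale $k$-connected if and only if for every $r$ there is an $R$ such that every map $S^i\to P_r(X)$ with $i\le k$ is null-homotopic in $P_R(X)$.
\end{lemma}
\begin{proof}
Every metric space embeds isometrically in a Banach space $E$. If $X\subset E$, then $P_r(X)$ maps affinely to the $r$-neighborhood of $X$. In the other direction, a map from a finite complex to a thickening of $X$ can be {\em discretized}: subdivide finely, and move each vertex to a nearby point of $X$. The result is an $R$-map, where $R$ depends only on the thickening.

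If $X$ is large scale $k$-connected, choose a $k$-connected thickening of its $r$-neighborhood in $E$. Fill a sphere of $P_r(X)$ there, and discretize the filling. This proves the condition.

Conversely, assume the condition. Let $Y\subset E$ be a thickening of $X$, and let $j\le k$. By discretizing and using straight line homotopies, we extend each $f:S^j\to Y$ to a map $\bar f:D^{j+1}\to E$ whose distance from $X$ is bounded independently of $f$. Arrange that $\bar f(u)=f(u/|u|)$ for $|u|\ge 1/2$. In the $\ell^1$ sum of $E$ with one copy of $\R\times\R^{j+1}$ for each $f$, adjoin to $Y$ the cells
$$\{(\bar f(u),(1-|u|)(1,u)) : u\in D^{j+1}\}.$$
The result $Y_1$ is a thickening of $Y$. A compact set meets only finitely many of the inner halves $|u|\le1/2$ of the cells, and the complement of the inner halves deformation retracts radially to $Y$. So any sphere of dimension at most $j$ in $Y_1$ can be pushed into $Y$. Hence $Y_1$ is $j$-connected if $Y$ is $(j-1)$-connected. Do this for $j=0,\dots,k$.
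\end{proof}

In particular we may replace $C_S(G')$ by its vertex set $G'$. Moreover, large scale $k$-connectivity passes from $Y$ to any {\em Lipschitz retract} $X$, meaning that the identity of $X$ is a composition of Lipschitz maps $X\to Y\to X$.

\begin{definition}
If $G$ is generated by a set $T$, let $\|g\|$ be the word length of $g\in G$ with respect to all commutators and all conjugates of elements of $T^{\pm1}$.
\end{definition}

This norm defines a bi-invariant metric, also denoted $d$. Each of the following operations moves a word by at most $1$: deleting a letter, deleting two mutually inverse subwords, and interchanging two adjacent subwords. A homomorphism which takes each generator to a generator, the inverse of a generator, or the identity is $1$-Lipschitz.

\begin{lemma}\label{retract}
If $T$ is finite, then $(G',\cl)$ is a Lipschitz retract of $(G,\|\cdot\|)$.
\end{lemma}
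\begin{proof}
The inclusion is $1$-Lipschitz. Write $G/G'$ as a product of cyclic groups, generated by the images of $t_1,\dots,t_m\in G$. Let $\tau(g)=t_1^{n_1}\cdots t_m^{n_m}$ represent $gG'$, with least nonnegative exponents in the finite factors, and put $\rho(g)=g\tau(g)^{-1}$. Then $\rho$ is a retraction to $G'$.

Multiplying $g$ by a commutator moves $\rho(g)$ by at most $1$. Multiplying $g$ by $t\in T^{\pm1}$ changes the exponents by one of finitely many vectors $e$. Up to $m$ commutators, $\tau(gt)$ then equals $\tau(g)t_1^{e_1}\cdots t_m^{e_m}$, so $\rho(g)$ moves a bounded amount. Finally, a conjugate of $t$ is a commutator times $t$.
\end{proof}

We will use the following form of obstruction theory twice.

\begin{lemma}\label{lifting}
Let $X,Y$ be metric spaces, let $c:X\times Y\to[0,\infty)$ be $1$-Lipschitz in the first variable, and put $Y(x,r)=\{y:c(x,y)\le r\}$. Suppose that
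\begin{enumerate}
\item for some $r_0$, every $Y(x,r_0)$ is nonempty;
\item for all $r,k$ there is an $R$ such that, for every $x$, every map from $S^k$ to $P_r(Y(x,r))$ is null-homotopic in $P_R(Y(x,R))$.
\end{enumerate}
Then for all $r,k$ there is an $R$ with the following property. Given an $r$-map $f:K\to X$ with $\dim K\le k$, we may subdivide $K$, replacing $f$ by its composition with a simplicial approximation to the identity, and find an $R$-map $\til f:K\to Y$ with $c(f(v),\til f(v))\le R$ for all vertices $v$.
\end{lemma}
\begin{proof}
We construct a continuous map on the $j$-skeleton which takes each simplex into $P_{R_j}(Y(f(v),R_j))$ for each of its vertices $v$. For $j=0$ use (1). If $v$ is a vertex of a $(j+1)$-simplex, the boundary of that simplex maps into $P_{R_j+r}(Y(f(v),R_j+r))$. Fill it using (2), and add $r$ to the resulting constant to account for the other vertices. At the end, take a simplicial approximation.
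\end{proof}

\section{Free groups}\label{free_section}

In this section $F$ is free on a finite set $T$, and we prove the following.

\begin{proposition}\label{free}
The space $(F,\|\cdot\|)$ is large scale $k$-connected for every $k$.
\end{proposition}

One would like to contract a family of words by erasing their letters one at a time. This works if the letters have names which are consistent across the family. The task is to supply such names.

Let $\Omega=\{\omega_1,\omega_2,\dots\}$ be a set of {\em tokens}. Give each token a {\em label} in $T^{\pm1}$, using each label infinitely often. Let $\til F$ be the free group on $\Omega$, with its norm $\|\cdot\|$, and let $\ell:\til F\to F$ be the homomorphism given by the labels. A {\em string} is a positive word in which no token is repeated. Let $\W\subset\til F$ be the space of strings. For $D\subset\Omega$, let $\sigma\setminus D$ be the string $\sigma$ with the tokens of $D$ erased. Erasing $D$ is $1$-Lipschitz, and
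$$d(\sigma\setminus D,\sigma\setminus D')\le|D\triangle D'|.$$

A {\em matching} is a finite set of disjoint pairs of tokens, where the two tokens in each pair have inverse labels. Let $\M$ be the set of matchings, with the metric $|\mu\triangle\mu'|$. For a matching $\mu$, or a union of matchings, let $\til F_\mu$ be the quotient of $\til F$ by the relations $\omega\omega'=1$ for $\{\omega,\omega'\}\in\mu$. Let $\|\cdot\|_\mu$ be its norm. Since $\ell$ factors through $\til F_\mu$, we have $\|\ell(\sigma)\|\le\|\sigma\|_\mu$. We write $\sigma\setminus\mu$ for the result of erasing all tokens which occur in $\mu$.

\begin{lemma}\label{bands}
For every $r$ there is a $C$ with the following property. If $\sigma$ is a string with $\|\ell(\sigma)\|\le r$, there are matchings $\emptyset=J_0\subset J_1\subset\dots\subset J_N$ with $|J_t|=t$, such that $\sigma\setminus J_N$ has at most $C$ tokens, and $d(\sigma,\sigma\setminus J_t)\le C$ in $\til F_{J_t}$ for all $t$.
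\end{lemma}
\begin{proof}
Start with the pairs which cancel in a free reduction of the word $\ell(\sigma)$, in the order in which they cancel. At these stages $\sigma=\sigma\setminus J_t$ in $\til F_{J_t}$. Let $w$ be the reduced word that remains.

We can write $w=cz$, where $\cl(c)\le r$ and $z$ has at most $r$ letters. By Culler \cite{Culler}, a cyclically reduced word of commutator length $g\ge1$ is, as a cyclic word, a concatenation of at most $12g-6$ subwords which are matched in mutually inverse pairs. The reduced word for $c$ has the form $uc_0u^{-1}$ with $c_0$ cyclically reduced, so it too consists of boundedly many inverse pairs of subwords. The word $w$ differs from it in at most $r$ letters at the end. Cutting out these letters and their partners, we divide $w$ into boundedly many inverse pairs of subwords and boundedly many single letters.

Now take these pairs of subwords in turn, and match the tokens of each pair in order from one end. At every stage, the part erased from $w$ consists of boundedly many pairs of subwords which are mutually inverse in $\til F_{J_t}$.
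\end{proof}

Put $\M(\sigma,r)=\{\mu\in\M:\|\sigma\|_\mu\le r\}$. The next proof is modeled on the first return map of an interval exchange.

\begin{lemma}\label{matchings}
For every $r$ there is an $R$ such that if $\|\ell(\sigma)\|\le r$, then $\M(\sigma,R)$ is nonempty, and every $r$-map to $\M(\sigma,r)$ is null-homotopic in $P_R(\M(\sigma,R))$.
\end{lemma}
\begin{proof}
Take $C$ and $J_t$ from Lemma~\ref{bands}. Then $\|\sigma\|_{J_N}\le2C$, which proves the first claim.

Let $\mu\in\M(\sigma,r)$. Form the graph with vertex set $\Omega$ and edge set $\mu\sqcup J_t$. Its components are paths and cycles, and a token outside $J_t$ has valence at most $1$. Let $\mu^t$ consist of $J_t$, together with the pair of ends of each nontrivial path whose ends both lie outside $J_t$. Such a path has odd length, so $\mu^t$ is a matching. Adding one pair to $\mu$ or to $J_t$ affects at most two components. Therefore
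$$d(\mu^t,\nu^t)\le4\,d(\mu,\nu),\qquad d(\mu^t,\mu^{t+1})\le4.$$

There is a $1$-Lipschitz homomorphism $\til F_{\mu\cup J_t}\to\til F_{\mu^t}$ which fixes the tokens outside $J_t$. Indeed, if a component contains such a token $\omega$, send its tokens alternately to $\omega$ and $\omega^{-1}$; and kill all other components. Hence
$$\|\sigma\|_{\mu^t}\le C+\|\sigma\setminus J_t\|_{\mu^t}\le C+\|\sigma\setminus J_t\|_{\mu\cup J_t}\le2C+\|\sigma\|_{\mu\cup J_t}\le2C+r.$$

So the maps $\mu\mapsto\mu^t$ deform the given $r$-map, within $\M(\sigma,2C+r)$, to a $4r$-map whose values all contain $J_N$. All matchings containing $J_N$ lie in $\M(\sigma,2C)$. Discarding the finitely many other pairs that occur, one at a time, we reach the constant map $J_N$.
\end{proof}

For $g\in F$, put $\W(g,r)=\{\sigma\in\W:d(g,\ell(\sigma))\le r\}$.

\begin{lemma}\label{strings}
For all $r,k$ there is an $R$ such that, for every $g$, every map from $S^k$ to $P_r(\W(g,r))$ is null-homotopic in $P_R(\W(g,R))$.
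\end{lemma}
\begin{proof}
We may assume that the map is an $r$-map $v\mapsto\sigma_v$. Using new tokens, choose disjoint strings $\tau$ and $\tau'$ such that $\tau'$ spells a word for $g$ and $\tau$ spells the inverse word. Append $\tau\tau'$ to every $\sigma_v$, growing it two tokens at a time from the middle. This does not change the images in $F$, so it deforms our map to $v\mapsto\sigma_v\tau\tau'$.

We have $\|\ell(\sigma_v\tau)\|\le r$. By Lemma~\ref{matchings}, Lemma~\ref{lifting} applies with $X=\W(1,r)$, $Y=\M$ and $c(\sigma,\mu)=\|\sigma\|_\mu$. After subdividing, we get an $R_1$-map $v\mapsto\mu_v$ with $\|\sigma_v\tau\|_{\mu_v}\le R_1$, where $R_1$ depends only on $r$ and $k$.

Let $D_{v,t}$ consist of $\omega_1,\dots,\omega_t$ and their partners in $\mu_v$, and put
$$f_t(v)=\big((\sigma_v\tau)\setminus D_{v,t}\big)\,\tau'.$$
Erasing $D_{v,t}$ defines a $1$-Lipschitz endomorphism of $\til F_{\mu_v}$, so $f_t(v)\in\W(g,R_1)$. For adjacent $v,v'$ we have $|D_{v,t}\triangle D_{v',t}|\le R_1$, so $f_t$ is an $(r+R_1)$-map. Consecutive $f_t$ differ by at most $2$, and $f_t$ is the constant map $\tau'$ for large $t$.
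\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
Let $f$ be an $r$-map from a $k$-sphere to $F$. By Lemma~\ref{strings}, Lemma~\ref{lifting} applies with $X=F$, $Y=\W$ and $c(g,\sigma)=d(g,\ell(\sigma))$. After subdividing, we get an $R$-map $\til f$ to $\W$ such that $\ell\circ\til f$ is within distance $R$ of $f$. Erasing $\omega_1,\omega_2,\dots$ in turn contracts $\til f$ in $P_{R+1}(\W)$. Since $\ell$ is $1$-Lipschitz, $f$ is null-homotopic in $P_{R'}(F)$ for some $R'$ depending only on $r$ and $k$.
\end{proof}

\section{Word-hyperbolic groups}\label{hyperbolic_section}

Fix a word-hyperbolic group $G$ and its Cayley graph for a finite generating set. Write $|xy|$ for distance in this graph and $(x|y)_q$ for the Gromov product. In this section, ``bounded'' means bounded by a constant depending only on the graph.

Choose an integer $\delta\ge1$ so that the points of geodesics $[q,x]$ and $[q,y]$ at equal distance $t\le(x|y)_q$ from $q$ are always within $\delta$ of each other. Then
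\begin{equation}\label{hyp}
(x_0|x_m)_q\ge\min_i\,(x_{i-1}|x_i)_q-\delta\lceil\log_2m\rceil
\end{equation}
for any $x_0,\dots,x_m$; see \cite{BH}, Chapter~III.H. Let $b$ be the number of vertices in a ball of radius $2\delta$. Choose an integer $A$ with
$$A\ge3\delta+\delta\lceil\log_2(3Ab+1)\rceil,$$
and put $L=2A$. Note that $L\ge10\delta$.

\begin{definition}
A {\em gate} $\alpha$ is an oriented geodesic edge path of length $2L$. We write $\alpha^-,\alpha^0,\alpha^+$ for its initial point, midpoint and terminal point, and $\bar\alpha$ for its reverse. The {\em type} of $\alpha$ is its $G$-orbit. Its {\em $E$-shadow} is
$$\Sh_E(\alpha)=\{y\in G:(\alpha^-|y)_{\alpha^+}\le E\}.$$
\end{definition}

There are finitely many types, and a gate is determined by its type and its midpoint.

Fix a vertex $q$ and a type. A {\em chain} from $y_0$ to $y_m$, where $m\ge1$, consists of points $y_0,\dots,y_m$ and gates $\beta_1,\dots,\beta_m$ of this type such that
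$$q\in\Sh_{2\delta}(\bar\beta_i)\quad\text{and}\quad y_{i-1},y_i\in\Sh_{2\delta}(\beta_i)\quad\text{for all }i.$$
The key point is that chains cannot spread far, however long they are.

\begin{lemma}\label{chain}
For any chain, put $n=\min_i|q\beta_i^+|$. Then $(y_0|y_m)_q\ge n-A>\delta$.
\end{lemma}
\begin{proof}
Each gate $\beta$ of the chain satisfies
\begin{equation}\label{away}
(q|\beta^-)_{\beta^+}=2L-(q|\beta^+)_{\beta^-}\ge2L-2\delta.
\end{equation}
Thus $n\ge2L-2\delta$, and $n-A>\delta$. If $y\in\Sh_{2\delta}(\beta)$, then \eqref{hyp} and \eqref{away} give $(q|y)_{\beta^+}\le3\delta$. Equivalently,
$$(y|\beta^+)_q\ge|q\beta^+|-3\delta.$$

We induct on $m$. A chain with a repeated gate can be shortened, so assume the $\beta_i$ are distinct. Let $\gamma_1,\dots,\gamma_l$ be those $\beta_i$, in order, with $|q\beta_i^+|<n+A$. Each maximal run of the other gates is a shorter chain, so by induction its two ends have Gromov product at least $n$ at $q$.

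We can therefore pass from $y_0$ to $y_m$, through $\gamma_1^+,\dots,\gamma_l^+$, in at most $3l+1$ steps, with at most three steps from $\gamma_j^+$ to $\gamma_{j+1}^+$, so that the ends of each step have Gromov product at least $n-3\delta$ at $q$. By \eqref{hyp} and the choice of $A$, it suffices to show that $l\le Ab$.

Suppose not. For $j\le Ab+1$, inequality \eqref{hyp} gives $(\gamma_1^+|\gamma_j^+)_q\ge n-A$. By \eqref{away}, the midpoint $\gamma_j^0$ is within $\delta$ of the point of $[q,\gamma_j^+]$ at distance $t_j=|q\gamma_j^+|-L$ from $q$. Since $n-2A\le t_j<n-A$, it is within $2\delta$ of the point of $[q,\gamma_1^+]$ at distance $t_j$ from $q$. There are only $A$ possible values of $t_j$, hence at most $Ab$ possible midpoints. But distinct gates of one type have distinct midpoints, a contradiction.
\end{proof}

Given a gate $\alpha$, consider chains for $q=\alpha^+$ and the type of $\alpha$. Let $V(\alpha)$ be the union of $\Sh_0(\alpha)$ with all points joined to it by such a chain. This definition is equivariant. By Lemma~\ref{chain} and \eqref{hyp},
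$$\Sh_0(\alpha)\subset V(\alpha)\subset\Sh_\delta(\alpha).$$
By construction, we also have:
\begin{itemize}
\item[$(*)$] If $\beta$ has the same type as $\alpha$ and $\alpha^+\in\Sh_{2\delta}(\bar\beta)$, then $\Sh_{2\delta}(\beta)$ is either contained in $V(\alpha)$ or disjoint from it.
\end{itemize}
This enlargement is similar in spirit to the perturbation of projections in \cite{BBFS}.

For $x,y\in G$, define
$$M(x,y)=\{\alpha:x\in V(\bar\alpha)\text{ and }y\in V(\alpha)\}.$$
These sets are equivariant, and $M(y,x)$ consists of the reverses of the gates in $M(x,y)$. Every subpath of length $2L$ of a geodesic $[x,y]$ belongs to $M(x,y)$. Conversely, if $\alpha\in M(x,y)$, then \eqref{hyp} gives $(x|y)_{\alpha^\pm}\le2\delta$, so $\alpha$ lies within bounded distance of $[x,y]$.

\begin{proposition}\label{stable}
If the vertex $m$ is within $2\delta$ of a geodesic $[x,y]$, then the symmetric difference of $M(x,y)$ and $M(x,m)\cup M(m,y)$ has bounded cardinality.
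\end{proposition}
\begin{proof}
Put $t(u)=|xu|$. All the gates concerned lie within bounded distance of $[x,y]$, so boundedly many have any given value of $t(\alpha^0)$. Let $D$ be a large constant. By the symmetry between $x$ and $y$, it suffices to count the gates $\alpha$ in the symmetric difference with $t(\alpha^0)<t(m)-D$. Such a gate is not in $M(m,y)$. So $x\in V(\bar\alpha)$, and $V(\alpha)$ contains exactly one of $y$ and $m$.

Suppose $\alpha,\beta$ are two such gates of the same type, with $t(\beta^0)>t(\alpha^0)+D$. For $D$ large, both $(x|\alpha^+)_{\beta^-}$ and $(y|m)_{\beta^+}$ exceed $2\delta$. Since $x\in\Sh_\delta(\bar\beta)$, inequality \eqref{hyp} gives $\alpha^+\in\Sh_{2\delta}(\bar\beta)$. Since one of $y,m$ lies in $\Sh_\delta(\beta)$, both lie in $\Sh_{2\delta}(\beta)$. This contradicts $(*)$. So each of the finitely many types contributes boundedly many gates.
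\end{proof}

{\em Globally stable cylinders} (\cite{RS}; see also \cite{PSZ}) are equivariant sets $C(x,y)=C(y,x)$ with two properties. First, $C(x,y)$ contains every geodesic $[x,y]$ and lies within bounded distance of it. Second, inside the ball of radius $(y|z)_x$ about $x$, the sets $C(x,y)$ and $C(x,z)$ agree outside boundedly many balls of bounded radius.

\begin{corollary}\label{cylinders}
Every word-hyperbolic group has globally stable cylinders.
\end{corollary}
\begin{proof}
Let $C(x,y)$ be the $2L$-neighborhood of $x$, $y$ and the gates of $M(x,y)$. Given $x,y,z$, choose $m$ within $2\delta$ of all three sides of a geodesic triangle on them. By Proposition~\ref{stable}, inside the given ball both $C(x,y)$ and $C(x,z)$ agree with $C(x,m)$, except near $m$ and near boundedly many gates.
\end{proof}

We next turn gates into words, using the slicing method of Rips--Sela \cite{RS}.

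\begin{proposition}\label{section}
If $G$ is torsion-free, it has a finite generating set $T$ such that $(G,\|\cdot\|)$ is a Lipschitz retract of $(F,\|\cdot\|)$, where $F$ is free on $T$.
\end{proposition}
\begin{proof}
Fix $x,y$, and put $t(u)=|xu|$. For each midpoint $u$ of a gate in $M(x,y)$, define
$$h(u)=\sum_{\beta\in M(x,y)}\sign\big(|u\beta^-|-|u\beta^+|\big).$$
If $t(u)-t(\beta^0)$ is large, then $u\in\Sh_{2\delta}(\beta)$, as in the last proof, and the term for $\beta$ is $+1$. Likewise this term is $-1$ if $t(\beta^0)-t(u)$ is large. Each value of $t$ is taken by the midpoints of boundedly many gates, and each integer in $[L,|xy|-L]$ is taken at least once. Hence $h(u')>h(u)$ whenever $t(u')-t(u)$ exceeds some constant.

Call the level sets of $h$ {\em slices}, and order them by $h$. Then slices have bounded diameter, consecutive slices are a bounded distance apart, and the first and last slices are within bounded distance of $x$ and $y$.

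Since $G$ is torsion-free, it acts freely on its nonempty finite subsets. So we can choose a base point in each such subset equivariantly. Let $p(x,y)$ be the sequence of base points of the slices; its terms are distinct. If $u,u'$ are a bounded distance apart, then $h(u)-h(u')$ depends only on the gates near $u$. So there is a constant $D$ such that the gates of $M(x,y)$ within distance $D$ of a point $c$ determine whether $c$ occurs in $p(x,y)$, and if so, its successor.

The steps in the sequence $x,p(x,y),y$ have bounded length. Let $T$ contain exactly one of $g,g^{-1}$ for each $g\ne1$ whose length is at most this bound. Reading the steps gives a word $w(x,y)\in F$ which maps to $x^{-1}y$. It satisfies $w(gx,gy)=w(x,y)$. It also satisfies $w(y,x)=w(x,y)^{-1}$, since exchanging $x$ and $y$ negates $h$.

Let $m$ be as in Proposition~\ref{stable}. Outside a set of bounded cardinality, $p(x,y)$ has the same terms and the same successors as the union of $p(x,m)$ and $p(m,y)$. Cut all three sequences at the exceptional terms. We see that $w(x,y)$ is obtained from $w(x,m)w(m,y)$ by permuting boundedly many subwords, and inserting or deleting boundedly many letters. So these two words are a bounded distance apart in $(F,\|\cdot\|)$.

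Taking $m$ near all three sides of a triangle, we conclude that $w(x,y)w(y,z)$ is a bounded distance from $w(x,z)$. Put $w(g)=w(1,g)$. Then $w(g^{-1})=w(g)^{-1}$, and $d(w(gh),w(g)w(h))$ is bounded. Therefore $w$ takes commutators and conjugates of generators to elements of bounded norm, and so $w$ is Lipschitz. It is a section of the $1$-Lipschitz projection $F\to G$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Lemma~\ref{retract} and Proposition~\ref{section}, $(G',\cl)$ is a Lipschitz retract of $(F,\|\cdot\|)$. Now apply Proposition~\ref{free}.
\end{proof}

\begin{definition}
Let $G'_a=\{g\in G':\cl(g)\ge a\}$. We say that $C_S(G')$ is {\em $k$-connected at infinity} if for every $r$ there is an $R$ with the following property. For every $a$ there is an $a'\ge a$ such that every map $S^i\to P_r(G'_{a'})$ with $i\le k$ is null-homotopic in $P_R(G'_a)$.
\end{definition}

The case $k=0$ is one-endedness. Given Theorem~A, the argument of \cite{CZ} for that case works in all dimensions.

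\begin{proof}[Proof of Theorem~B]
We use Lemma~4.8 of \cite{CZ}. It provides constants $K_1,K_2$, depending only on $G$, with the following property. For every finite subset of $G$, there are a commutator $s$ and a quasimorphism $\phi$ of defect at most $K_2$, such that $\phi$ vanishes on the subset and $|\phi(s^j)-j|\le K_1$ for all $j$.

Let $f$ be an $r$-map from $S^i$ to $G'_{a'}$. By Theorem~A it is null-homotopic in a finite subcomplex $\Delta$ of $P_R(G')$, where $R\ge r+1$ depends only on $G$, $r$ and $k$. Choose $s$ and $\phi$ for the set of values of $f$. On $G'$ we have $|\phi|\le K_2(7\cl+1)$ (\cite{CZ}, Lemma~2.8). So for every value $g$ of $f$ and every $j\ge0$,
$$\cl(gs^j)\ge\max\Big\{a'-j,\ \frac{j-K_1-2K_2}{7K_2}\Big\}.$$
This is at least $a$ if $a'=a+7K_2a+K_1+2K_2$. Thus the $r$-maps $fs^j$ give a homotopy from $f$ to $fs^N$ in $P_{r+1}(G'_a)$. Since $\cl(s^N)\to\infty$, the translate $\Delta s^N$ lies in $P_R(G'_a)$ for large $N$, and $fs^N$ contracts there.
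\end{proof}

In Proposition~\ref{section} we needed $G$ to be torsion-free in order to choose base points and letters. We have not been able to settle the following.

\begin{question}
Does Theorem~A hold for word-hyperbolic groups with torsion?
\end{question}

\section{Failure of large scale $2$-connectivity}\label{example_section}

We construct a group acting on a CAT(0) square complex which contains flat planes of arbitrarily large period, any two of which overlap very little. Each plane gives a $2$-sphere in $P_4(G')$. We detect these spheres by counting, in the manner of Brooks \cite{Brooks} and Hull--Osin \cite{HO}, but with values in the $0$-cycles of a torus.

\subsection{The group}
For $n\ge2$ let $Y_n=\R^2/2n\Z^2$, tiled by unit squares. Denote its vertices by $\langle i,j\rangle$. Let $e_{ij}$ and $e'_{ij}$ be the edges from $\langle i,j\rangle$ to $\langle i+1,j\rangle$ and to $\langle i,j+1\rangle$ respectively. Let $f_{ij}$ be the face with boundary $e_{ij}+e'_{i+1,j}-e_{i,j+1}-e'_{ij}$.

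Take free groups $C_0,C_1,D_0,D_1$ of rank $4$, each written as a free product of two factors of rank $2$. Put $N=300n^2$. A {\em block} for $Y_n$ is a word $a^eb^{N-e}$ with $0<e<N$, where $a,b$ is the basis of one of the factors. A {\em section} is a product of $100$ blocks from one factor. Give the edges $e_{ij}$ and $e'_{ij}$ of $Y_n$ {\em labels}
$$c_{ij}\in C_{i\bmod2},\qquad d_{ij}\in D_{j\bmod2}.$$
Each label is a commutator $uvu^{-1}v^{-1}$, where $u$ and $v$ are sections from the two factors of the group in question. There are enough blocks to do this recursively, for all $n$, without using any block twice. We suppress $n$ from the notation for labels.

For $\epsilon,\eta\in\{0,1\}$, let $B_{\epsilon\eta}$ be the quotient of $C_\epsilon*D_\eta$ by the {\em face relators}
$$c_{ij}\,d_{i+1,j}\,c_{i,j+1}^{-1}\,d_{ij}^{-1},$$
for all $n$ and all faces of $Y_n$ with $(i,j)\equiv(\epsilon,\eta)$ modulo $2$. Each label in $C_\epsilon$ or $D_\eta$ occurs exactly once among these relators.

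\begin{lemma}\label{vertex_group}
This presentation of $B_{\epsilon\eta}$ is aspherical. The groups $C_\epsilon$ and $D_\eta$ embed in $B_{\epsilon\eta}$ and meet trivially. Every relation $cdc'd'=1$ with nontrivial $c,c'\in C_\epsilon$ and $d,d'\in D_\eta$ is a face relator, up to cyclic permutation and inversion.
\end{lemma}
\begin{proof}
A face relator for $Y_n$ consists of $16$ sections or their inverses, each of length $100N$. A subword of length $106N$ has at least $3N$ letters in each of two consecutive sections. In each of them it contains a whole block with a letter on either side. This identifies both sections and their signs, and hence the position of the subword among all relators and their inverses. So the presentation satisfies $C'(1/12)$. No relator is a proper power, so the presentation is aspherical (\cite{LyS}).

By Greendlinger's lemma (\cite{LyS}, Chapter~V), a nonempty reduced word which is trivial in $B_{\epsilon\eta}$ contains more than $3/4$ of a cyclic permutation of a relator or its inverse. It therefore contains two whole consecutive labels, and part of a label on either side. So it has at least four syllables in $C_\epsilon*D_\eta$, which proves the second claim.

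If the word is $cdc'd'$, it follows that some relator, after cyclic permutation and inversion, has the form $c_0dc'd_0'$. Then $c_0c^{-1}=(d_0')^{-1}d'$ lies in $C_\epsilon\cap D_\eta$, so $c=c_0$ and $d'=d_0'$.
\end{proof}

Sapir (\cite{Sapir}, Theorem~1.1) proved that a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation. Choose such an embedding $B_{\epsilon\eta}\subset A_{\epsilon\eta}$. We need no further control over it, because Lemma~\ref{vertex_group} describes the short relations between $C_\epsilon$ and $D_\eta$ in any overgroup.

Form a square of groups over the unit square $Q$. The face group is trivial, the vertical sides carry $C_0,C_1$, the horizontal sides carry $D_0,D_1$, and the corners carry the $A_{\epsilon\eta}$. Let $G$ be its direct limit.

The link at a corner is the coset graph of $C_\epsilon$ and $D_\eta$ in $A_{\epsilon\eta}$, which has girth at least $4$. So the square of groups is nonpositively curved, and hence developable (\cite{BH}, II.12.28). That is, $G$ acts on a CAT(0) square complex $Z$ with strict fundamental domain $Q$ and the given stabilizers. Two squares $gQ$ and $g'Q$ share a side exactly when $g^{-1}g'$ lies in one of the four side groups.

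The stabilizer of each $i$-cell has a finite classifying space of dimension at most $2-i$. So $G$ has a finite $2$-dimensional classifying space (\cite{Geoghegan}, \S~6.1), and therefore a finite aspherical presentation.

\subsection{Flats}
Fix $n$, and extend the labels of $Y_n$ periodically to $\Z^2$. By the face relators there is a map $p:\Z^2\to G$ with
$$p(0,0)=1,\qquad p(i+1,j)=p(i,j)c_{ij},\qquad p(i,j+1)=p(i,j)d_{ij}.$$
The squares $p(i,j)Q$ fit together to form a plane $\Phi_n$. At each vertex its link is an embedded $4$-cycle in a bipartite graph, so it is a full subgraph. Hence $\Phi_n$ is embedded and convex in $Z$. Give the lower left corner of the square $p(i,j)Q$ the coordinates $(i,j)$.

A {\em flat} is a $G$-translate of $\Phi_n$. The label between two adjacent squares of a flat determines their coordinates modulo $2n$, and hence determines the whole flat. So flats which share two adjacent squares are equal, and the coordinates on a flat are well defined up to translation by $2n\Z^2$.

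We use standard facts about hyperplanes \cite{Sageev}. The vertical hyperplanes of $Z$ are pairwise disjoint, so they are the edges of a dual tree $T_1$. Similarly the horizontal hyperplanes are the edges of a tree $T_2$. Then $Z$ embeds equivariantly in $T_1\times T_2$, and contains the square $K\times H$ exactly when $K$ crosses $H$. The hyperplanes crossing a given one form a subtree of the other tree. Each flat $\Phi$ is a product of lines $\ell_1(\Phi)\times\ell_2(\Phi)$.

\begin{lemma}\label{isolation}
\begin{enumerate}
\item Two consecutive edges of $T_1$, or of $T_2$, lie in the line of at most one flat.
\item A hyperplane which does not cross a flat $\Phi$ crosses at most one of the hyperplanes that do.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H,H'$ be consecutive edges of $\ell_2(\Phi)$. The hyperplanes crossing both form a subtree of $T_1$ containing $\ell_1(\Phi)$. We claim that this subtree equals $\ell_1(\Phi)$.

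If not, it contains an edge $K$ which meets $\ell_1(\Phi)$ only in a vertex. Let $K_0$ be an edge of $\ell_1(\Phi)$ at that vertex. The squares $K_0\times H$, $K_0\times H'$, $K\times H'$, $K\times H$ form a $4$-cycle around a vertex of $\Phi$. By Lemma~\ref{vertex_group} this cycle reads a face relator. The first two squares lie in $\Phi$, and the label between them occurs only once among the relators of the vertex group. So the whole cycle lies in $\Phi$, a contradiction.

The claim also holds with the trees exchanged. It shows that two flats whose lines contain $H,H'$ share two adjacent squares, which gives (1). A hyperplane crossing two hyperplanes of $\Phi$ crosses two consecutive ones, which gives (2).
\end{proof}

\subsection{Counting}
Let $\mathcal A_n$ be the group of integral cellular $0$-boundaries in $Y_n$. For $\xi\in\mathcal A_n$, let $|\xi|$ be the least $\ell^1$ norm of an integral $1$-chain with boundary $\xi$. Below, $O(1)$ denotes an element of $\mathcal A_n$ whose norm is bounded independently of $n$.

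\begin{lemma}\label{counting}
There is a map $\phi:G\to\mathcal A_n$ such that $\phi(g^{-1})=-\phi(g)$ and
$$\phi(gh)=\phi(g)+\phi(h)+O(1),\qquad\phi\big(p(i,j)^{-1}p(i',j')\big)=2\langle i',j'\rangle-2\langle i,j\rangle+O(1).$$
\end{lemma}
\begin{proof}
Fix a flat $\Phi=\ell_1\times\ell_2$. For a vertex $x=(x_1,x_2)$ of $Z$, let $i(x)$ and $j(x)$ be the coordinates of the points of $\ell_1$ and $\ell_2$ nearest to $x_1$ and $x_2$.

If $x_1\in\ell_1$, put $\hat\jmath(x)=j(x)$. Otherwise, let $K$ be the first edge on the path from $\ell_1$ to $x_1$, and let $\hat\jmath(x)$ be the minimum of $j$ over all vertices of $Z$ beyond the hyperplane $K$. A hyperplane of $\ell_2$ which separates two such vertices also separates $\Phi$, which lies on the other side of $K$; so it crosses $K$. By Lemma~\ref{isolation}(2), the minimum exists and $|\hat\jmath(x)-j(x)|\le1$. The purpose of this definition is that $i(x)$ and $\hat\jmath(x)$ depend only on $K$.

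If $|i(x)-i(y)|\ge2$, put
$$\phi^1_\Phi(x,y)=\langle i(y),\hat\jmath(x)\rangle-\langle i(x),\hat\jmath(x)\rangle+\langle i(y),\hat\jmath(y)\rangle-\langle i(x),\hat\jmath(y)\rangle.$$
Otherwise put $\phi^1_\Phi(x,y)=0$. Define $\phi^2_\Phi$ in the same way, exchanging the roles of the two coordinates, and put $\phi_\Phi=\phi^1_\Phi+\phi^2_\Phi$. Without the hats and the cutoffs, $\phi_\Phi(x,y)$ would telescope to $2\langle i(y),j(y)\rangle-2\langle i(x),j(x)\rangle$. Therefore
\begin{equation}\label{near}
\big|\phi_\Phi(x,y)-2\langle i(y),j(y)\rangle+2\langle i(x),j(x)\rangle\big|\le8.
\end{equation}

Let $\phi(x,y)=\sum_\Phi\phi_\Phi(x,y)$, summed over all flats. The sum is finite by Lemma~\ref{isolation}(1). It is $G$-invariant and antisymmetric. We claim that
$$|\phi(x,y)+\phi(y,z)+\phi(z,x)|\le288.$$

Consider the tripod spanned by $x_1,y_1,z_1$ in $T_1$, with center $m$. If $m\notin\ell_1(\Phi)$, then two of the three points lie beyond the same edge $K$. They have the same $i$ and $\hat\jmath$, so the three $\phi^1_\Phi$ terms sum to zero. These terms also vanish if $\ell_1(\Phi)$ shares fewer than two edges with the tripod. In the remaining case, $\ell_1(\Phi)$ contains a segment of length $2$ which lies in the tripod and contains $m$. There are at most six such segments, and hence at most six such flats.

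The same holds for $T_2$. So at most $12$ flats contribute, and by \eqref{near} each contributes at most $24$. This proves the claim.

Now let $o$ be a corner of $Q$, and put $\phi(g)=\phi(o,go)$. The first two assertions follow. For the third, note that if $x,y\in\Phi_n$, then no other flat contributes to $\phi(x,y)$, by Lemma~\ref{isolation}(1). Since $p(i,j)o$ is a corner of the square $p(i,j)Q$, the assertion follows from \eqref{near}.
\end{proof}

In particular $\phi$ is $O(1)$ on commutators. So it is Lipschitz on $(G',\cl)$, with a constant independent of $n$.

We can now prove our third theorem. The last step is a discrete form of Almgren's construction \cite{Almgren}, which turns a family of cycles into a homology class.

\begin{proof}[Proof of Theorem~C]
For $0\le i,j\le2n$, put
$$r_{ij}=p(0,j)^{-1}p(i,j)=c_{0j}\cdots c_{i-1,j},\qquad g_{ij}=r_{ij}r_{i0}^{-1}.$$
All labels are commutators, so $g_{ij}\in G'$. We have $r_{i+1,j}=r_{ij}c_{ij}$ and $r_{i,j+1}=d_{0j}^{-1}r_{ij}d_{ij}$. So changing $i$ or $j$ by $1$ moves $g_{ij}$ by at most $2$. If $i=0$ or $j\in\{0,2n\}$, then $g_{ij}=1$. If $i=2n$, then $r_{ij}$ is conjugate to $r_{i0}$, so $g_{ij}$ is a commutator.

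Triangulate $[0,2n]^2$ by adding a diagonal to each unit square, and cone off its boundary to obtain a sphere $\Sigma$. Sending $(i,j)$ to $g_{ij}$ and the cone point to $1$ defines a $4$-map $\Sigma\to G'$. By Lemma~\ref{counting}, $\phi(g_{ij})=\psi_{ij}+O(1)$, where
$$\psi_{ij}=2\big(\langle i,j\rangle-\langle0,j\rangle-\langle i,0\rangle+\langle0,0\rangle\big).$$
Note that $\psi_{ij}$ vanishes on the boundary of $[0,2n]^2$.

Suppose that $C_S(G')$ is large scale $2$-connected. By Lemma~\ref{rips} and relative simplicial approximation, our map extends to an $R_0$-map on a triangulated $3$-ball with boundary $\Sigma$, where $R_0$ is independent of $n$. Compose with $\phi$, and adjust the values on $\Sigma$ by $O(1)$. We obtain an $R$-map $\psi$ from the ball to $\mathcal A_n$, which equals $\psi_{ij}$ at $(i,j)$ and $0$ at the cone point. Here $R\ge8$ is independent of $n$. Take $n>3R$.

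We assign to each oriented edge $vw$ of the ball a $1$-chain $\theta(vw)$ in $Y_n$, of norm at most $R$ and with boundary $\psi(w)-\psi(v)$. On $\Sigma$ we choose these explicitly:
\begin{itemize}
\item the edge from $(i,j)$ to $(i+1,j)$ gets $2(e_{ij}-e_{i0})$;
\item the edge from $(i,j)$ to $(i,j+1)$ gets $2(e'_{ij}-e'_{0j})$;
\item a diagonal gets the sum along two sides of its square;
\item an edge to the cone point gets $0$.
\end{itemize}
For each triangle $\Delta$ of the ball, $\theta(\partial\Delta)$ is a $1$-cycle of norm at most $3R$. It is too short to wrap around $Y_n$, so it bounds a $2$-chain $\theta(\Delta)$ of norm at most $9R^2$.

On $\Sigma$ we again choose explicitly. The boundary of the unit square at $(i,j)$ is sent to $2\partial f_{ij}$. So we may give one of its two triangles $2f_{ij}$ and the other $0$. The triangles of the cone get $0$. Then
$$\theta(\Sigma)=2\sum_{i,j}f_{ij}\ne0.$$

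On the other hand, $\theta$ takes the boundary of each tetrahedron to a $2$-cycle of norm at most $36R^2<4n^2$. Every nonzero $2$-cycle in $Y_n$ has norm at least $4n^2$, so all these cycles vanish. Summing over the tetrahedra gives $\theta(\Sigma)=0$. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Almgren} F. Almgren, {\em The homotopy groups of the integral cycle groups}, Topology {\bf 1} (1962), 257--299.

\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, {\em Acylindrical actions on projection complexes}, Enseign. Math. {\bf 65} (2019), 1--32.

\bibitem{BGKM} M. Brandenbursky, \'S. Gal, J. K\c{e}dra and M. Marcinkowski, {\em The cancellation norm and the geometry of bi-invariant word metrics}, Glasg. Math. J. {\bf 58} (2016), 153--176.

\bibitem{BH} M. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

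\bibitem{Brooks} R. Brooks, {\em Some remarks on bounded cohomology}, Ann. of Math. Stud. {\bf 97} (1981), 53--63.

\bibitem{CZ} D. Calegari and D. Zhuang, {\em Large scale geometry of commutator subgroups}, Algebr. Geom. Topol. {\bf 8} (2008), 2131--2146.

\bibitem{Culler} M. Culler, {\em Using surfaces to solve equations in free groups}, Topology {\bf 20} (1981), 133--145.

\bibitem{Geoghegan} R. Geoghegan, {\em Topological methods in group theory}, Springer, 2008.

\bibitem{Gromov} M. Gromov, {\em Asymptotic invariants of infinite groups}, LMS Lecture Note Ser. {\bf 182}, Cambridge Univ. Press, 1993.

\bibitem{HO} M. Hull and D. Osin, {\em Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. {\bf 13} (2013), 2635--2665.

\bibitem{KKMMM} M. Kawasaki, M. Kimura, S. Maruyama, T. Matsushita and M. Mimura, {\em Coarse group theoretic study on stable mixed commutator length}, arXiv:2306.08618.

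\bibitem{LaS} N. Lazarovich and M. Sageev, {\em Globally stable cylinders for hyperbolic CAT(0) cube complexes}, arXiv:2107.13292.

\bibitem{LV} A. Leitner and F. Vigolo, {\em An invitation to coarse groups}, Lecture Notes in Math. {\bf 2339}, Springer, 2023.

\bibitem{LyS} R. Lyndon and P. Schupp, {\em Combinatorial group theory}, Springer, 1977.

\bibitem{MSV} A. Minasyan, A. Sisto and F. Vigolo, {\em On automorphisms, quasimorphisms, and coarse automorphisms of acylindrically hyperbolic groups}, arXiv:2509.04238.

\bibitem{OAI} OpenAI, {\em A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, github.com/openai/math.

\bibitem{PSZ} H. Petyt, D. Spriano and A. Zalloum, {\em Stable cylinders and fine structures for hyperbolic groups and curve graphs}, arXiv:2501.13600.

\bibitem{RS} E. Rips and Z. Sela, {\em Canonical representatives and equations in hyperbolic groups}, Invent. Math. {\bf 120} (1995), 489--512.

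\bibitem{Sageev} M. Sageev, {\em Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. {\bf 71} (1995), 585--617.

\bibitem{Sapir} M. Sapir, {\em A Higman embedding preserving asphericity}, J. Amer. Math. Soc. {\bf 27} (2014), 1--42; arXiv:1103.3873.

\end{thebibliography}

\end{document}
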